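\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\RR}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\LL}{\mathcal L}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\title[Linearly stable sign changing solutions]{On the existence of linearly stable sign changing bound states of a semilinear equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $N\ge2$ we construct a smooth nonlinearity $g$ such that
$$i\psi_t+\Delta\psi+g(|\psi|^2)\psi=0,\quad x\in\RR^N,$$
has linearly stable radial standing waves with any prescribed number of nodes. Stability holds for all $H^1$ perturbations, radial or not. Under the nonlinear flow, a perturbation of size $\delta$ stays of that size, modulo phase and translation, for a time of order $1/\delta$. For a given number of nodes, linear stability holds for an open set of nonlinearities, which contains polynomials. Hence the conjecture that excited states are unstable for every nonlinearity fails at the linear level.
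\end{abstract}

\maketitle

\section{Introduction and main results}

This paper concerns the stability of sign changing solutions of
$$\Delta u+f(u)=0,\quad x\in\RR^N,\quad N\ge2,\leqno(P)$$
where $f$ is smooth and odd and $f'(0)=-\omega<0$. By a bound state we mean a nontrivial solution of the radial problem
\begin{equation}\label{ode}
u''+\frac{N-1}{r}u'+f(u)=0,\qquad u'(0)=0,\quad \lim_{r\to\infty}u(r)=0.
\end{equation}
If we write $f(s)=g(s^2)s-\omega s$, each bound state gives a standing wave $e^{i\omega t}u(|x|)$ of
\begin{equation}\label{nls}
i\psi_t+\Delta\psi+g(|\psi|^2)\psi=0.
\end{equation}

Berestycki and Lions \cite{bl} found infinitely many bound states under very general assumptions. Bound states with a prescribed number of zeros were obtained by Jones and K\"upper \cite{jk} and by McLeod, Troy and Weissler \cite{mtw}. Cort\'azar, Garc\'{\i}a-Huidobro and Yarur \cite{cghy} obtained them for the $m$-Laplacian and a wide class of nonlinearities, which includes the bistable ones considered below. For $f(s)=|s|^{p-1}s-s$ the number of zeros determines the bound state up to sign, as shown by Tang \cite{tang} for $N\ge3$ and by Zhang and Zhang \cite{zz} for $N=2$.

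The next question is whether these solutions persist under the evolution \eqref{nls}. For the power nonlinearity with $p<1+4/N$ the positive bound state is stable \cite{cl,w1,w2}. The known theorems on sign changing ones point the other way. Grillakis \cite{g1} and Jones \cite{j} found an exponentially growing mode for $p>1+4/N$, and Georgiev and Ohta \cite{go} showed that such a mode implies orbital instability. Cuccagna \cite{cu} proved that excited states fail a restrictive form of linear stability, in which all internal modes are required to have positive energy. C\^ote and Le Coz \cite{clc} record the conjecture that all excited states are unstable, whatever the nonlinearity, and take the existence of a growing mode as the hypothesis of their instability theorems. As far as we know, the evidence for linearly stable excited states either involves an external potential, see \cite{ty}, or is numerical and concerns complex valued vortices, see \cite{pw,cgnt}.

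We will show that sign changing bound states can be linearly stable, in every dimension and with any number of zeros. Setting $\psi=e^{i\omega t}(u+v+iw)$ and linearizing gives $\partial_t(v,w)=\LL(v,w)$, where
$$\LL(v,w)=(L_-w,-L_+v),\qquad L_+=-\Delta-f'(u),\quad L_-=-\Delta-\frac{f(u)}{u}.$$
The operator $\LL$ generates a group on the real space $\mathcal X=H^1(\RR^N)\times H^1(\RR^N)$. We use the notion of stability that Weinstein \cite{w1} established for ground states.

\begin{definition}\label{def}
A bound state $u$ is \emph{linearly stable} if there are a radial $\phi\in H^2$ with $L_+\phi=u$ and $\int\phi u\ne0$, and a constant $C$, such that
$$\|e^{t\LL}(v,w)\|_{\mathcal X}\le C\|(v,w)\|_{\mathcal X}\quad\text{for all }t\in\RR$$
whenever, in $L^2(\RR^N)$,
\begin{equation}\label{orth}
v\perp u,\ x_1u,\dots,x_Nu,\qquad w\perp\phi,\ \partial_1u,\dots,\partial_Nu.
\end{equation}
\end{definition}

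Conditions \eqref{orth} define an invariant complement of
\begin{equation}\label{Z}
Z=\operatorname{span}\{(0,u),\ (\phi,0),\ (\partial_iu,0),\ (0,x_iu)\ :\ 1\le i\le N\}.
\end{equation}
This space corresponds to changes of phase, frequency, position and velocity, and $\LL^2=0$ on it. In particular, linear stability implies that the spectrum of $\LL$ is purely imaginary.

With $F(s)=\int_0^sf$, the nonlinearities of our first theorem satisfy
\begin{enumerate}
\item[$(f_1)$] $f\in C^\infty(\RR)$ is odd and $f'(0)<0$;
\item[$(f_2)$] there is $\gamma\in(\frac12,2)$ such that $f<0$ in $(0,\frac12)$, $f>0$ in $(\frac12,\gamma)$, $f(\gamma)=0$ and $F(\gamma)>0$.
\end{enumerate}
Thus they have the sign pattern of the cubic--quintic nonlinearity, and they are covered by the existence theorem of \cite{cghy}.

\begin{theorem}\label{main}
Let $N\ge2$ and $k\ge1$. There exists $f$ satisfying $(f_1)$--$(f_2)$ for which $(P)$ has a linearly stable bound state with exactly $k$ zeros in $(0,\infty)$. Such a bound state also exists for every smooth odd nonlinearity sufficiently close to $f$ in $C^1[-\gamma,\gamma]$.
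\end{theorem}

A single Schr\"odinger equation can have such states for all $k$.

\begin{theorem}\label{main2}
Let $N\ge2$. There exists $g\in C_c^\infty([0,\infty))$ with $g(0)=0$ such that, for every $k\ge1$ and every $\omega$ in a nonempty open interval depending on $k$, equation \eqref{nls} has a standing wave $e^{i\omega t}u$, where $u$ is a linearly stable bound state with exactly $k$ zeros. Moreover, there are $c,C,\delta_0>0$, depending on $u$, such that if $\|\psi(0)-u\|_{H^1}\le\delta\le\delta_0$, then
\begin{equation}\label{long}
\inf_{\vartheta\in\RR,\ y\in\RR^N}\|\psi(t)-e^{i\vartheta}u(\cdot-y)\|_{H^1}\le C\delta\quad\text{for }|t|\le c/\delta.
\end{equation}
\end{theorem}

\begin{remark}
These theorems disprove the linear form of the instability conjecture, already for real radial solutions. They do not disprove orbital instability on longer time scales. Our bound states have modes of negative energy, and the mechanism discussed in \cite{cu} may still act slowly. Also, the functions $g$ that we construct are not monotone.
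\end{remark}

The solutions consist of a large ball and $k$ concentric shells, on which $u$ is alternately close to $1$ and $-1$, separated by thin walls. The walls can be translated almost independently. As a result $L_+$ has negative directions only in the spherical harmonics of degree $0$ and $1$, and the corresponding eigenvalues are very small. The negative directions of $L_-$ come from jumps of the phase across the walls, whose strength is governed by the integral of $\sqrt{-2F}$. We choose this integral so that $L_-$ has one negative direction per zero in degree $1$, and none in degree $2$. The negative directions of the two operators then pair up into slow oscillations.

Flat profiles are also the setting of the stable vortices computed in \cite{pw}, and the slow oscillations resemble those of a trapped dark soliton, which behaves as a particle of negative mass \cite{ba}. The counting of negative directions follows ideas of \cite{g2,kks,cpv}, but we prove what we need.

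Section \ref{prel} gives a criterion for linear stability in terms of quadratic forms. In section \ref{exist} we construct $f$ and $u$, verify the criterion and prove both theorems. Section \ref{final} contains examples and open questions.

\section{Some properties of the linearized problem}\label{prel}

In this section $f$ satisfies $(f_1)$, $\omega=-f'(0)$, and $u$ is a bound state. Recall that $u$ and its derivatives decay exponentially.

Let $X_0$ be the space of real radial $H^1$ functions, and let $X_\ell=\{v\in X_0: v/r\in L^2\}$ for $\ell\ge1$. We write $\ip{\cdot}{\cdot}$ and $\|\cdot\|$ for the product and norm of $L^2(r^{N-1}dr)$. On spherical harmonics of degree $\ell$, the operators $L_\pm$ act as the operators $L_\pm^\ell$ associated with the forms
\begin{align*}
Q_+^\ell[v]&=\int_0^\infty\Bigl(v'^2+\frac{\ell(\ell+N-2)}{r^2}v^2-f'(u)v^2\Bigr)r^{N-1}dr,\\
Q_-^\ell[w]&=\int_0^\infty\Bigl(w'^2+\frac{\ell(\ell+N-2)}{r^2}w^2-\frac{f(u)}{u}w^2\Bigr)r^{N-1}dr
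\end{align*}
on $X_\ell$. Each $L_\pm^\ell$ has essential spectrum $[\omega,\infty)$ and simple eigenvalues, and
\begin{equation}\label{ker}
L_-^0u=0,\qquad L_+^1u'=0,\qquad L_-^1(ru)=-2u'.
\end{equation}

For a form $Q$, let $n(Q)$ and $\bar n(Q)$ be the largest dimensions of subspaces on which $Q$ is negative definite and nonpositive, respectively. For the forms above they count the negative and the nonpositive eigenvalues, and
\begin{equation}\label{mono}
\bar n(Q_\pm^{\ell+1})\le n(Q_\pm^\ell).
\end{equation}
We will often use the following standard fact. If the sum of a coercive form and a weakly continuous form is positive definite on a closed subspace, then it is coercive there.

We say that $u$ has \emph{property $(S_k)$} if
\begin{enumerate}
\item[(a)] $Q_+^2$ and $Q_-^2$ are positive definite;
\item[(b)] $n(Q_+^1)\ge k$ and $n(Q_-^1)\ge k$;
\item[(c)] for some $\Omega\in(0,\omega)$ the form
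$$Q_+^0[v]+Q_-^0[w]-2\Omega\ip vw$$
is positive definite on a closed subspace of $X_0\times X_0$ of codimension at most $k+1$.
\end{enumerate}
Since $Q^1_\pm\ge Q^0_\pm$, condition (c) gives
\begin{equation}\label{count}
\bar n\bigl(Q_+^\ell[v]+Q_-^\ell[w]-2\Omega\ip vw\bigr)\le k+1,\qquad \ell=0,1.
\end{equation}

\begin{lemma}\label{index}
Assume $(S_k)$. Then
$$n(Q_+^0)=k+1,\qquad n(Q_-^0)=n(Q_+^1)=n(Q_-^1)=k,$$
the operators $L_+^0$ and $L_-^1$ are invertible, and $u$ has exactly $k$ zeros.
\end{lemma}

\begin{proof}
Taking $v=0$ or $w=0$ in \eqref{count}, we get $\bar n(Q_\pm^\ell)\le k+1$ for $\ell=0,1$. By (b) and \eqref{ker}, $n(Q_+^1)=k$ and $\bar n(Q_+^1)=k+1$. Then \eqref{mono} gives $n(Q_+^0)=\bar n(Q_+^0)=k+1$. Similarly,
$$k\le n(Q_-^1)\le\bar n(Q_-^1)\le n(Q_-^0)=\bar n(Q_-^0)-1\le k.$$
Thus $u$ is the $(k+1)$-th eigenfunction of $L_-^0$, and it has $k$ zeros by Sturm's oscillation theorem.
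\end{proof}

\begin{lemma}\label{modes}
Assume $(S_k)$ and let $\phi=(L_+^0)^{-1}u$. Then $\ip\phi u<0$. For each $\ell\in\{0,1\}$ there are $v_i,w_i\in X_\ell$ and $\lambda_i\in(0,\Omega)$, $1\le i\le k$, such that
\begin{equation}\label{pairs}
L_+^\ell v_i=\lambda_iw_i,\qquad L_-^\ell w_i=\lambda_iv_i,\qquad\ip{v_i}{w_j}=-\delta_{ij}.
\end{equation}
\end{lemma}

\begin{proof}
Set $(A,B,e)=(L_-^0,L_+^0,u)$ if $\ell=0$ and $(A,B,e)=(L_+^1,L_-^1,u')$ if $\ell=1$. We use the same letters for operators and their forms. In both cases $n(A)=k$, $\ker A=\RR e$, and $B$ is invertible. With $T=A-\Omega^2B^{-1}$ we have
$$A[x]+B[y]-2\Omega\ip xy=T[x]+B[y-\Omega B^{-1}x].$$
Hence $\bar n(T)+n(B)\le k+1$ by \eqref{count}.

If $\ell=0$, it follows that $T$ is positive definite. In particular $-\Omega^2\ip\phi u=T[u]>0$. If $\ell=1$, it follows that $\bar n(T)\le1$, while by \eqref{ker}
$$T[u']=\frac{\Omega^2}2\ip{ru}{u'}=-\frac{N\Omega^2}4\|u\|^2<0.$$
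So in both cases $X_\ell=\RR e\oplus X'$, where $X'$ is the $T$-orthogonal complement of $e$, and $T$ is positive definite on $X'$. It is coercive there, because $\Omega<\omega$ and $B^{-1}-(\omega-\Delta)^{-1}$ is compact.

Give $X'$ the scalar product $T$. The form $A$ has index $k$ on $X'$, so the bounded self-adjoint operator that represents it has orthogonal eigenvectors $x_1,\dots,x_k$ with eigenvalues $-\tau_i<0$. The identity $A(x_i,x)=-\tau_iT(x_i,x)$ holds for $x\in X'$. It also holds for $x=e$, where both sides vanish. Therefore
$$Ax_i=\lambda_i^2B^{-1}x_i,\qquad\lambda_i=\Omega\Bigl(\frac{\tau_i}{1+\tau_i}\Bigr)^{1/2}.$$
Let $y_i=\lambda_iB^{-1}x_i$. Then $Ax_i=\lambda_iy_i$ and $By_i=\lambda_ix_i$, and $\ip{x_i}{y_j}=\lambda_j^{-1}A(x_i,x_j)$ is a diagonal matrix with negative diagonal entries. Normalizing gives \eqref{pairs}.
\end{proof}

\begin{proposition}\label{crit}
A bound state with property $(S_k)$ is linearly stable.
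\end{proposition}

\begin{proof}
The group $e^{t\LL}$ preserves the energy and the symplectic form
$$H[(v,w)]=\int_{\RR^N}(vL_+v+wL_-w),\qquad \varpi((v,w),(\tilde v,\tilde w))=\int_{\RR^N}(v\tilde w-w\tilde v),$$
which are related by $H(\xi,\eta)=\varpi(\LL\xi,\eta)$. Let $K=(N+1)k$. By (a) and Lemma \ref{index}, $n(H)=2K+1$, and $\ker H$ is spanned by $(0,u)$ and the $(\partial_iu,0)$.

Multiply the functions of Lemma \ref{modes} by orthonormal spherical harmonics of degree $0$ and $1$. This gives $K$ pairs $v_i,w_i$ that satisfy \eqref{pairs} in $\RR^N$. Let $Y$ be the span of the $2K$ vectors $(v_i,0)$, $(0,w_i)$. Then $\LL Y=Y$, $H$ is negative definite on $Y$, and $\varpi$ is nondegenerate on $Y$.

The space $Z$ in \eqref{Z} is invariant, and $\varpi$ is nondegenerate on it because $\int\phi u\ne0$ and $\int x_iu\,\partial_ju=-\frac12\delta_{ij}\int u^2$. As $\LL^2Z=0$ and $\LL^2Y=Y$, the spaces $Y$ and $Z$ are $\varpi$-orthogonal. If $V$ denotes the $\varpi$-orthogonal complement of $Y\oplus Z$, then
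\begin{equation}\label{split}
\mathcal X=Y\oplus Z\oplus V.
\end{equation}
The three spaces are invariant under $e^{t\LL}$ and $H$-orthogonal, and $Y\oplus V$ is the space defined by \eqref{orth}.

Since $H[(\phi,0)]=\int\phi u<0$, the form $H$ is nonpositive on $Y\oplus\RR(\phi,0)\oplus\ker H$. This subspace of $Y\oplus Z$ already has dimension $\bar n(H)$. Hence $H$ is positive definite, and therefore coercive, on $V$. It follows that $H[\xi_V]-H[\xi_Y]$ is conserved and equivalent to $\|\xi\|^2_{\mathcal X}$ on $Y\oplus V$.
\end{proof}

\begin{proposition}\label{open}
Let $u$ have property $(S_k)$ and let $\gamma>\|u\|_\infty$. Every smooth odd $\tilde f$ sufficiently close to $f$ in $C^1[-\gamma,\gamma]$ has a bound state $\tilde u$ with property $(S_k)$ and $\|\tilde u\|_\infty<\gamma$.
\end{proposition}

\begin{proof}
Consider the equation $U-(\omega-\Delta)^{-1}(\tilde f(U)+\omega U)=0$ in the space of continuous radial functions vanishing at infinity. At $(U,\tilde f)=(u,f)$ its derivative in $U$ is a compact perturbation of the identity. An element of its kernel decays exponentially and lies in $\ker L_+^0=\{0\}$. The implicit function theorem gives a bound state $\tilde u$ for $\tilde f$, uniformly close to $u$. The potentials $\tilde f'(\tilde u)$ and $\tilde f(\tilde u)/\tilde u$ are then uniformly close to $f'(u)$ and $f(u)/u$. Thus (b) persists. So do (a) and (c), since the forms there are coercive on the spaces in question.
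\end{proof}

The last result of this section is a variant of the modulation argument of \cite{w2}.

\begin{proposition}\label{nonlin}
If $g\in C_c^\infty([0,\infty))$ and $u$ has property $(S_k)$, then \eqref{long} holds.
\end{proposition}

\begin{proof}
Equation \eqref{nls} is globally well posed in $H^1$ and conserves mass, momentum and energy, see \cite{caz}. As long as $\psi$ stays near the orbit of $u$, the implicit function theorem gives $C^1$ functions $\vartheta(t)$, $y(t)$ such that
$$\psi=e^{i\vartheta}(u+\xi)(\cdot-y),\qquad\xi=v+iw,\qquad v\perp x_ju,\quad w\perp\phi.$$
Let $a(t)=\|\xi(t)\|_{H^1}$, so that $a(0)\le C\delta$, and decompose $\xi$ according to \eqref{split}.

By conservation of mass and momentum, $\int vu$ and $\int w\partial_ju$ are $O(\delta+a^2)$. Hence $\|\xi_Z\|_{\mathcal X}\le C(\delta+a^2)$. The action is conserved, is of class $C^2$, and has $u$ as a critical point with Hessian $H$. Hence $H[\xi]\le C\delta^2+o(a^2)$. Since $H$ is coercive on $V$, we obtain, while $a$ is small,
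\begin{equation}\label{aY}
a\le C(\delta+\|\xi_Y\|_{\mathcal X}).
\end{equation}
The equation for $\xi$ is
$$\xi_t=\LL\xi-i(\dot\vartheta-\omega)(u+\xi)+\dot y\cdot\nabla(u+\xi)+O(|\xi|^2),$$
where the last term is bounded pointwise. The functions spanning $Y$ and $Z$ belong to all Sobolev spaces $H^s$, and so are bounded. Differentiating the orthogonality conditions gives $|\dot\vartheta-\omega|+|\dot y|\le Ca$. As $iu$ and $\partial_ju$ belong to $Z$, projecting onto $Y$ gives $\dot\xi_Y=\LL\xi_Y+O(a^2)$. The group is bounded on $Y$, so \eqref{aY} yields
$$a(t)\le C_1\delta+C_1\Bigl|\int_0^ta(s)^2ds\Bigr|.$$
By continuity, $a\le2C_1\delta$ for $|t|\le(8C_1^2\delta)^{-1}$, if $\delta$ is small.
\end{proof}

\section{Existence of stable bound states, proof of Theorems \ref{main} and \ref{main2}}\label{exist}

Fix $N$, $k$ and a number $\kappa$ with
\begin{equation}\label{kappa}
\frac{N-1}{N}<\kappa<\frac{2N}{N+2}.
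\end{equation}
For a sufficiently small $b\in(0,\frac14)$ we can choose $\Phi\in C^\infty([0,\infty))$ such that
\begin{gather*}
\Phi(s)=s\ \text{ on }[0,2b],\qquad\Phi(s)=1-s\ \text{ on }[1-2b,\infty),\\
\Phi'>0\ \text{ on }[0,\tfrac12),\qquad\Phi'<0\ \text{ on }(\tfrac12,\infty),\qquad (N-1)\int_0^1\Phi=\kappa.
\end{gather*}
Set $F_0=-\Phi^2/2$ and $f_0=F_0'$. Thus $f_0(s)=-s$ on $[0,2b]$ and $f_0(s)=1-s$ for $s\ge1-2b$.

For $q\in(0,\frac12)$ and $\Theta\in H^1((q,1)\cup(1,1/q))$, let $[\Theta]=\Theta(1^+)-\Theta(1^-)$ and
$$\mathcal E_\ell(\Theta)=\Bigl(\int_q^1+\int_1^{1/q}\Bigr)\Bigl(\Theta'^2+\frac{\ell(\ell+N-2)}{x^2}\Theta^2\Bigr)x^{N-1}dx.$$
We fix $q$ so small that
\begin{gather}
\mathcal E_1(\Theta_*)<\kappa[\Theta_*]^2\ \text{ for some $\Theta_*$ vanishing near $q$ and $1/q$},\label{q1}\\
\mathcal E_2(\Theta)\ge\kappa(1+4q^2)[\Theta]^2\ \text{ for all }\Theta.\label{q2}
\end{gather}
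This is possible by \eqref{kappa}. For \eqref{q1}, cut off near $0$ and $\infty$ the function equal to $\frac{N-1}Nx$ on $(0,1)$ and to $-\frac1Nx^{1-N}$ on $(1,\infty)$, which has a jump of size $1$ and energy $\frac{N-1}N$. For \eqref{q2}, note that on each interval the minimizer with a given value at $1$ is a combination of $x^2$ and $x^{-N}$. The two minima are $(2+o(1))\Theta(1^-)^2$ and $(N+o(1))\Theta(1^+)^2$ as $q\to0$, and $2s^2+Nt^2\ge\frac{2N}{N+2}(s-t)^2$.

From now on $\e>0$ is small, and
$$R_j=q^{2j},\qquad r_j=R_j/\e\quad(0\le j\le k),\qquad r_{k+1}=0.$$
The constants $c,C>0$ do not depend on $\e$, and $o(1)$ refers to $\e\to0$.

\begin{lemma}\label{profile}
For small $\e$ there are a function $f$ satisfying $(f_1)$--$(f_2)$, a bound state $u$, and numbers $\alpha_j=1+O(\sqrt\e)$ and $\rho_j\in[r_j-C|\log\e|,r_j)$, $0\le j\le k$, with the following properties. We call $W_j=[\rho_j,r_j]$ the walls and $P_j=[r_{j+1},\rho_j]$ the plateaus, and $\operatorname{dist}(r)$ denotes the distance to the union of the walls.
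\begin{enumerate}
\item[(i)] $f=f_0$ on $[0,1-b]$, and $|u|<\gamma=\alpha_k$.
\item[(ii)] $u(r_0)=b$ and $0<u<b$ on $(r_0,\infty)$. Outside the walls, $f'(u)=-1$ and $|u'|\le Ce^{-\operatorname{dist}(r)/2}$. On $P_j$,
$$(-1)^ju\ge1-b,\qquad\bigl||u|-\alpha_j\bigr|\le Ce^{-\operatorname{dist}(r)/2}.$$
\item[(iii)] $u'$ has exactly $k$ zeros $m_0,\dots,m_{k-1}$ in $(0,\infty)$, and $m_j$ is at bounded distance from the midpoint of $P_j$. Moreover,
$$|u'|\le C,\qquad\int_{W_j}u'^2\,dr\ge c,\qquad\int_{W_j}\frac{dr}{u'^2}\le\frac C\e.$$
\item[(iv)] $u$ has exactly $k$ zeros $z_j\in W_j$, $1\le j\le k$, and
$$\frac{u'(z_j)^2}2=\frac{\beta_j+o(1)}{r_j},\qquad\kappa\le\beta_j\le\kappa(1+3q^2).$$
\end{enumerate}
\end{lemma}

\begin{proof}
We solve the equation from infinity towards the origin, and we extend $f$ each time $|u|$ reaches new values. The function $f$ is always understood to be odd.

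The radial equation $\Delta y=y$ has positive solutions $y_\pm$, given by modified Bessel functions, such that $y_+$ is regular at $0$ and
\begin{equation}\label{bessel}
y_\pm=r^{-(N-1)/2}e^{\pm r}(1+O(1/r)),\qquad y_\pm'/y_\pm=\pm1+O(1/r)
\end{equation}
as $r\to\infty$. For $\rho\in[r_j/2,r_j]$, let $\bar y$ be the solution on $[r_{j+1},\rho]$ that equals $1$ at both ends if $j<k$, and let $\bar y=y_+/y_+(\rho)$ if $j=k$. Then $0<\bar y\le1$. By \eqref{bessel}, the outward derivative of $\bar y$ at each nonzero endpoint is $1+O(\e)$, and $\bar y+|\bar y'|\le Ce^{-d/2}$, where $d$ is the distance to the nonzero endpoints. If $j<k$, then $\bar y$ has one critical point, at bounded distance from the midpoint. If $j=k$, its only critical point is $0$.

We also use the energy
\begin{equation}\label{energy}
I(r)=\frac{u'(r)^2}2+F(u(r))=(N-1)\int_r^\infty\frac{u'(t)^2}t\,dt.
\end{equation}
At each stage, $u$ will have at most $k+1$ intervals of monotonicity, with $|u|\le2$ and $|F-F_0|\le C\e$ on the range of $|u|$. For $r\ge r_k/2$ we then get $I(r)\le C\e\sup_{t\ge r}|u'(t)|\le C\e(1+I(r))^{1/2}$. Therefore
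\begin{equation}\label{speed}
0<I\le C\e,\qquad u'^2=\Phi(|u|)^2+O(\e)\qquad\text{for }r\ge r_k/2.
\end{equation}
Also, $|u'|\ge\Phi(|u|)\ge b$ wherever $b\le|u|\le1-b$.

To start, let $a_0=1-b$, $\alpha_{-1}=1$, $f=f_0$ on $[0,a_0]$, and $u=by_-/y_-(r_0)$ on $[r_0,\infty)$. Continued to the left, $u$ reaches the value $a_0$ at a point $\tilde\rho_0=r_0-O(1)$. This is the case $j=0$ of the following statement.

\medskip
\noindent$(H_j)$ The function $f$ is defined and smooth on $[0,a_j]$, equals $f_0$ on $[0,a_0]$, is positive on $[a_0,a_j]$, equals $\alpha_{j-1}-s$ near $a_j$, and satisfies $|F-F_0|\le C\e$. The solution is defined on $[\tilde\rho_j,\infty)$, where $0<r_j-\tilde\rho_j\le C|\log\e|$. It satisfies $|u|\le a_j=(-1)^ju(\tilde\rho_j)$, and $u'^2\ge c\e$ on $[\tilde\rho_j,r_j]$. If $j\ge1$, then $a_j$ and $\alpha_{j-1}$ are $1+O(\sqrt\e)$.

\medskip
Assume $(H_j)$. Since $f$ is odd, we may suppose that $u(\tilde\rho_j)>0$. Let $s_j=|u'(\tilde\rho_j)|$.

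\medskip
\noindent{\bf Step 1. The plateau.} Let $\eta$ be smooth and nondecreasing, with $\eta=0$ on $(-\infty,0]$ and $\eta=1$ on $[1,\infty)$. For $\alpha\in[a_j+s_j/2,a_j+2s_j]$ and small $\delta>0$, set
$$f(s)=\alpha_{j-1}+(\alpha-\alpha_{j-1})\,\eta\Bigl(\frac{s-a_j}\delta\Bigr)-s,\qquad s\ge a_j.$$
This is a smooth extension, positive on $[a_j,\alpha)$. It is bounded on $[a_j,a_j+\delta]$ independently of $\delta$. Hence the solution reaches the value $a_j+\delta$ at a point $\rho_j<\tilde\rho_j$, and $\rho_j\to\tilde\rho_j$ and $|u'|\to s_j$ on $[\rho_j,\tilde\rho_j]$ as $\delta\to0$ with $\e$ fixed, uniformly in $\alpha$. Both $\rho_j$ and $u'(\rho_j)$ depend continuously on $\alpha$.

On $P_j=[r_{j+1},\rho_j]$, the function $\alpha-(\alpha-a_j-\delta)\bar y$ takes values where $f(s)=\alpha-s$, so it solves the equation. It continues $u$ precisely when
$$(\alpha-a_j-\delta)\,\bar y'(\rho_j)=|u'(\rho_j)|.$$
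Since $\bar y'(\rho_j)=1+O(\e)$, for $\delta$ small enough the intermediate value theorem gives a solution $\alpha=\alpha_j$, and
$$\alpha_j=a_j+s_j(1+O(\e)).$$
By \eqref{speed}, $s_0=b+O(\e)$, and $s_j=O(\sqrt\e)$ for $j\ge1$. So $\alpha_0=1+O(\e)$ and $|f-f_0|\le C\e$ on $[a_0,\alpha_0]$ when $j=0$. When $j\ge1$, we have $\alpha_j=1+O(\sqrt\e)$, and $|f-f_0|\le C\sqrt\e$ on the interval $[a_j,\alpha_j]$, which has length $O(\sqrt\e)$. In both cases $|F-F_0|\le C\e$ on $[0,\alpha_j]$.

If $j=k$, the construction is complete. Otherwise let $m_j$ be the critical point of $u$ in $P_j$, and put $a_{j+1}=u(m_j)=\alpha_j-O(e^{-c/\e})$. We keep the definition of $f$ only on $[0,a_{j+1}]$.

\medskip
\noindent{\bf Step 2. The next wall.} Continue $u$ to the left of $r_{j+1}$ as long as $|u|<a_{j+1}$ and $r>r_{j+1}/2$. The function $F$ decreases on $[0,\frac12]$ and increases on $[\frac12,a_{j+1}]$, and $F(a_{j+1})=I(m_j)>0$. Hence
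\begin{equation}\label{gain}
\tfrac12u'(r)^2\ge I(r)-I(m_j)>0,
\end{equation}
and $u$ is monotone. While $u\ge\frac12$, the monotonicity of $I$ and $F$ gives $|u'|\ge|u'(r_{j+1})|\ge s_j/2\ge c\sqrt\e$. Once $u<\frac12$, the solution has crossed $[\frac12,1-b]$, so that $I(r)-I(m_j)\ge c\e$ by \eqref{energy}. By \eqref{gain}, $u'^2\ge c\e$ in this case too. Together with \eqref{speed} this gives
\begin{equation}\label{lower}
u'^2\ge c\bigl(\Phi(|u|)^2+\e\bigr).
\end{equation}
The zeros of $\Phi$ are simple, so the continuation has length at most
$$C\int_0^2(\Phi^2+\e)^{-1/2}ds\le C|\log\e|.$$
It therefore ends at a point $\tilde\rho_{j+1}$ where $u=-a_{j+1}$, and $(H_{j+1})$ holds.

\medskip
\noindent{\bf Step 3. Conclusion.} Statements (i) and (ii) follow from the construction. So does $(f_2)$, because $F(\gamma)>F(u(0))=I(0)>0$. Estimate \eqref{lower} holds on every wall, and hence
$$\int_{W_j}\frac{dr}{u'^2}\le C\int_0^2(\Phi^2+\e)^{-3/2}ds\le\frac C\e.$$
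The rest of (iii) is clear.

For (iv), the zeros of $u$ and $u'$ divide $(z_j,\infty)$ into $2j$ intervals. On each of them $|u|$ is monotone, with limits $0$ and $1+o(1)$ at the ends. By \eqref{speed}, the integral of $u'^2$ over such an interval is $\int_0^1\Phi+o(1)$. By (ii), it is concentrated within a distance $o(1/\e)$ of the adjacent wall. Thus \eqref{energy} gives
$$r_jI(z_j)=\beta_j+o(1),\qquad\beta_j=\kappa\sum_{i=0}^{j-1}\Bigl(\frac{R_j}{R_i}+\frac{R_j}{R_{i+1}}\Bigr),$$
and $1\le\beta_j/\kappa\le1+2q^2/(1-q^2)\le1+3q^2$.
\end{proof}

We now verify $(S_k)$ for this bound state, for which $\omega=1$. It is convenient to multiply all forms and scalar products by $\e^{N-1}$, that is, to use the measure
$$d\mu=(\e r)^{N-1}dr.$$
It is comparable to $dr$ on $[qr_k,2r_0]$.

The intervals $J_j=[\frac34r_j,\frac54r_j]$ are disjoint, and $u'\ne0$ on them by (iii). Choose smooth functions with $\chi_0^2+\dots+\chi_k^2+\chi_*^2=1$ and derivatives $O(\e)$, such that $\chi_j$ is supported in $J_j$ and equals $1$ on $[\frac78r_j,\frac98r_j]$. For $v,w\in X_0$ define $p,d\in\RR^{k+1}$ by
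$$p_j=\frac{v(r_j)}{u'(r_j)},\qquad d_j=\int\chi_ju'w\,d\mu,\qquad0\le j\le k.$$

\begin{lemma}\label{minus}
For small $\e$, $n(Q_-^1)\ge k$ and $Q_-^2$ is positive definite. Moreover, for each $w\in X_0$ there is a number $M\ge0$ such that
\begin{gather}
\e\|w\|^2+\sup_{r\ge qr_k}w^2\le CM^2,\label{m1}\\
Q_-^0[w]\ge\frac\e2M^2-C\e|d|^2.\label{m2}
\end{gather}
\end{lemma}

\begin{proof}
The set $\{|u|<b\}$ consists of $G_0=(r_0,\infty)$ and of intervals $G_j=(g_j^-,g_j^+)\subset W_j$ containing $z_j$, $1\le j\le k$. On these intervals $\Delta u=u$. On the complement $\mathcal O$ we write $w=\theta u$, and we set
$$\theta_j^\pm=\theta(g_j^\pm)\ \ (j\ge1),\qquad\theta_0^-=\theta(r_0),\quad\theta_0^+=0,\qquad t_j=\theta_j^+-\theta_j^-.$$
On each $G_j$ let $h$ be the solution of $\Delta h=h$ with the same boundary values as $w$. On $G_0$ this means $h=\theta_0^-u$. Define
$$D=\int_{\mathcal O}u^2\theta'^2d\mu+\sum_{j=0}^k\int_{G_j}\bigl((w-h)'^2+(w-h)^2\bigr)d\mu,\qquad M^2=\frac D\e+|t|^2.$$

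\medskip
\noindent{\bf Claim 1.} With terms $o(1)$ that do not depend on $w$,
\begin{equation}\label{jump}
Q_-^0[w]=D-\e\sum_{j=1}^kR_j^{N-2}(\beta_j+o(1))\,t_j^2,
\end{equation}
and $|h(z_j)|\le C\sqrt\e\,|t_j|$ for $j\ge1$.

Integrate by parts, using the equation for $u$ on $\mathcal O$ and the equation for $h$ on each $G_j$. The boundary terms at $r_0$ cancel, and we find
$$Q_-^0[w]=D+\sum_{j=1}^k\Bigl[\theta\,(\e r)^{N-1}(uh'-hu')\Bigr]_{g_j^-}^{g_j^+}.$$
The Wronskian $r^{N-1}(uh'-hu')$ is constant on $G_j$. So the $j$-th term equals
\begin{equation}\label{term}
-(\e z_j)^{N-1}h(z_j)u'(z_j)\,t_j.
\end{equation}
Let $h_1$ and $h_2$ solve $\Delta y=y$ with Cauchy data $(1,0)$ and $(0,1)$ at $z_j$. On $G_j$ we have $u=u'(z_j)h_2$, and $h-h(z_j)h_1$ is a multiple of $u$. Since $u'(z_j)\to0$, the distances $|g_j^\pm-z_j|$ tend to infinity. Then $h_1/h_2=\pm1+o(1)$ at $g_j^\pm$ by \eqref{bessel}, and so
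$$t_j=(2+o(1))\,h(z_j)/u'(z_j).$$
The claim follows from this identity, \eqref{term} and Lemma \ref{profile}(iv).

\medskip
\noindent{\bf Claim 2.} Estimates \eqref{m1} and \eqref{m2} hold.

On an interval of length $l$ contained in $\mathcal O\cap[qr_k,\infty)$, the oscillation of $\theta$ is at most $C\sqrt{lD}\le C\sqrt{\e l}\,M$. Starting from $\theta_0^-=-t_0$ and moving inwards, we get $|\theta|\le CM$ on that set. On the $G_j$ we have $|w-h|\le C\sqrt D$, and $|h|\le CM$ by the maximum principle. This bounds the supremum in \eqref{m1}. For the $L^2$ bound we use in addition the decay of $h$ on $G_0$ and Poincar\'e's inequality
$$\int_0^{qr_k}(\theta-\theta(qr_k))^2d\mu\le C\e^{-2}D\le CM^2/\e.$$

Next let $\widehat W_j=\{|r-r_j|\le\e^{-1/2}\}$, which contains $W_j$. For $j\ge1$, the function $h-\theta_j^\pm u$ solves $\Delta y=y$ between $z_j$ and $g_j^\pm$ and vanishes at $g_j^\pm$. It is therefore bounded there by $|h(z_j)|$. With Claim 1 and the bounds above, we obtain
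$$|w-\theta_j^\pm u|\le C\e^{1/4}M\quad\text{on }\widehat W_j\cap\{\pm(r-z_j)>0\}.$$
Similarly, $|w-\theta_0^-u|\le C\e^{1/4}M$ on $\widehat W_0$. By Lemma \ref{profile}, $\int_{J_j}|u'|\le C$ and $\int_{J_j\setminus\widehat W_j}|u'|=o(1)$. At the ends of $\widehat W_j$ we have $u^2=1+o(1)$, except at the right end of $\widehat W_0$, where $u=o(1)$. Integrating $uu'=(u^2/2)'$, we conclude that
$$d_j=\tfrac12R_j^{N-1}t_j+o(1)M,\qquad0\le j\le k.$$
Hence $|t|^2\le C|d|^2+o(1)M^2$. By \eqref{jump}, $Q_-^0[w]\ge\e M^2-C\e|t|^2$, and \eqref{m2} follows.

\medskip
\noindent{\bf Claim 3.} $n(Q_-^1)\ge k$.

Extend the function $\Theta_*$ of \eqref{q1} by zero. For $1\le j\le k$, define $w_j$ by $\theta(r)=\Theta_*(r/z_j)$ on $\mathcal O$, and by $w_j=h$ on the intervals $G_i$. For small $\e$ these functions are supported in the disjoint intervals $(qr_j,r_j/q)$. In the variable $x=r/z_j$, $u^2\to1$ boundedly on $(q,1/q)\setminus\{1\}$. Also $\int_{G_j}w_j^2r^{-2}d\mu=O(\e^2|\log\e|)$. Thus \eqref{jump} gives
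$$Q_-^1[w_j]=\e R_j^{N-2}\bigl(\mathcal E_1(\Theta_*)-\beta_j[\Theta_*]^2+o(1)\bigr),$$
which is negative because $\beta_j\ge\kappa$.

\medskip
\noindent{\bf Claim 4.} $Q_-^2$ is positive definite.

Let $w\in X_2$ and $D_2=D+2N\|w/r\|^2$. For $j\ge1$ set
$$\hat t_j=\theta(r_j+\e^{-1/2})-\theta(r_j-\e^{-1/2}),$$
so that $\e|\hat t_j-t_j|^2\le C\sqrt\e\,D$. On the set $U_j=(qr_j,r_j/q)\setminus\widehat W_j$ we have $u^2=1+o(1)$ uniformly. In the variable $x=r/r_j$, its two components are mapped onto $(q,1)$ and $(1,1/q)$ by affine maps that tend to the identity. So \eqref{q2} gives
$$\int_{U_j}u^2\Bigl(\theta'^2+\frac{2N}{r^2}\theta^2\Bigr)d\mu\ge(1-o(1))\,\kappa(1+4q^2)\,\e R_j^{N-2}\hat t_j^2.$$
The sets $U_j$ are disjoint. Summing over $j$ and replacing $\hat t_j$ by $t_j$, we get
$$\kappa(1+4q^2)\,\e\sum_{j=1}^kR_j^{N-2}t_j^2\le(1+o(1))D_2.$$
Since $\beta_j\le\kappa(1+3q^2)$, it follows from \eqref{jump} that $Q_-^2[w]\ge cD_2$.
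\end{proof}

\begin{lemma}\label{plus}
For small $\e$, $n(Q_+^1)\ge k$ and $Q_+^2$ is positive definite. Moreover, for each $v\in X_0$ there is a number $A\ge0$ such that
\begin{equation}\label{p1}
\|v\|^2\le C\Bigl(|p|^2+\frac A\e\Bigr),\qquad Q_+^0[v]\ge\frac A2-C\e^2|p|^2,
\end{equation}
and, for $w$ and $M$ as in Lemma \ref{minus},
\begin{equation}\label{p2}
|\ip vw-p\cdot d|\le C\sqrt{A/\e}\;M.
\end{equation}
\end{lemma}

\begin{proof}
The restrictions of $u'$ to its $k+1$ nodal intervals span a subspace of $X_1$ on which $Q_+^1$ vanishes. As $\ker L_+^1=\RR u'$, we have $n(Q_+^1)\ge k$.

On $J_j$ write $\chi_jv=\zeta_ju'$. Since $L_+^1u'=0$,
$$A_j:=Q_+^1[\chi_jv]=\int_{J_j}u'^2\zeta_j'^2\,d\mu.$$
Set $A=\sum_jA_j+\|\chi_*v\|^2$. Let $S$ be the set where some cutoff has nonzero derivative. Since $f'(u)=-1$ on the support of $\chi_*$, the IMS localization formula gives
\begin{equation}\label{ims}
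Q_+^\ell[v]\ge A+\bigl(\ell(\ell+N-2)-(N-1)\bigr)\sum_j\Bigl\|\frac{\chi_jv}r\Bigr\|^2-C\e^2\int_Sv^2d\mu.
\end{equation}

Let $\hat\zeta_j$ equal $\zeta_j$ on $W_j$, and extend it to $J_j$ as a continuous function that is constant on each side of $W_j$. As $\zeta_j(r_j)=p_j$, Lemma \ref{profile}(iii) and the Cauchy--Schwarz inequality give $|\hat\zeta_j-p_j|^2\le CA_j/\e$.

Outside the walls, the function $y=(\e r)^{(N-1)/2}|u'|$ satisfies
$$y''=\Bigl(1+\frac{N^2-1}{4r^2}\Bigr)y\ge y$$
wherever $u'\ne0$, and it vanishes at $0$, at the points $m_i$ and at infinity. Integrating $(y'^2-y^2)'=2y'(y''-y)$ from these points, we see that $|y'|\ge y$, with $y$ decreasing away from the walls. Let $\eta=\zeta_j-\hat\zeta_j$, which vanishes on $W_j$. On the part of $J_j$ to the right of $W_j$ we obtain
$$\int y^2\eta^2dr\le-\int yy'\eta^2dr\le\int y^2\eta\eta'\,dr,$$
and hence $\int y^2\eta^2\le\int y^2\eta'^2$. The same holds on the left. We have shown that
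\begin{equation}\label{dec}
\chi_jv=(p_j+b_j)u'+\tilde v_j\ \text{ on }J_j,\qquad\sup|b_j|^2\le CA/\e,\quad\|\tilde v_j\|^2\le A,
\end{equation}
where $b_j=\hat\zeta_j-p_j$ and $\tilde v_j=\eta u'$.

Since $c\le\int_{J_j}u'^2d\mu\le C$, the first estimate in \eqref{p1} follows from \eqref{dec}. The second then follows from \eqref{ims}, which gives $Q_+^0[v]\ge A-C\e^2\|v\|^2$.

On $S$ we have $|u'|\le Ce^{-c/\e}$. So \eqref{dec} also gives
$$\int_Sv^2d\mu\le CA+o(1)|p|^2,\qquad\|\chi_jv/r\|^2\ge c\e^2p_j^2-C\e A.$$
By \eqref{ims}, $Q_+^2[v]\ge\frac12A+c\e^2|p|^2$, which is positive for $v\ne0$ by \eqref{p1}.

Finally, by \eqref{dec},
$$\ip vw-p\cdot d=\sum_j\int_{J_j}(b_ju'+\tilde v_j)\chi_jw\,d\mu+\ip{\chi_*v}{\chi_*w}.$$
As $\int_{J_j}|u'|\le C$, the right side is at most $C\sqrt{A/\e}\,\sup_{r\ge qr_k}|w|+C\sqrt A\,\|w\|$ in absolute value. Now \eqref{m1} gives \eqref{p2}.
\end{proof}

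\begin{proof}[{\bf Proof of Theorem \ref{main}}]
Take $f$ and $u$ from Lemma \ref{profile}. Conditions (a) and (b) of $(S_k)$ are contained in Lemmas \ref{minus} and \ref{plus}. For (c), consider the closed subspace of $X_0\times X_0$ defined by the $k+1$ conditions
$$d=-\sqrt\e\,p.$$
By \eqref{m2}, \eqref{p1} and \eqref{p2}, there is $C_1$, independent of $\e$ and $\Omega$, such that on this subspace
\begin{multline*}
Q_+^0[v]+Q_-^0[w]-2\Omega\ip vw\\
\ge\tfrac12(A+\e M^2)+(2\Omega\sqrt\e-C_1\e^2)|p|^2-\frac{C_1\Omega}\e(A+\e M^2).
\end{multline*}
Choose $\Omega=C_1\e^{3/2}$. For small $\e$ we have $\Omega<1=\omega$, and the right side is at least $\frac14(A+\e M^2)+C_1\e^2|p|^2$. By \eqref{m1} and \eqref{p1}, this vanishes only if $v=w=0$. Hence $u$ has property $(S_k)$. The theorem follows from Lemma \ref{index} and Propositions \ref{crit} and \ref{open}.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{main2}}]
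For each $k$ let $f_k$ be the nonlinearity just constructed, with the same $\Phi$ and $b$ for all $k$. As $f_k(s)=-s$ on $[0,2b]$, there is $g_k\in C_c^\infty((0,\infty))$, vanishing on $(0,4b^2]$, such that
$$\Gamma_k(s):=g_k(s^2)s=f_k(s)+s\quad\text{for }|s|\le2.$$
By Proposition \ref{open}, there is $\eta_k\in(0,1)$ such that every smooth odd $\tilde f$ with $|\tilde f'-f_k'|\le\eta_k$ on $[-2,2]$ has a bound state with property $(S_k)$. Set
$$g(s)=\sum_{i\ge1}\omega_i\,g_i(b^{-2i}s).$$
Here the numbers $\omega_i>0$ are chosen to decrease so fast that the series converges with all its derivatives, and that $\sum_{i>k}\omega_i\|\Gamma_i'\|_\infty\le\eta_k\omega_k/2$ for every $k$. Then $g\in C_c^\infty([0,\infty))$ and $g(0)=0$.

The substitution $u(x)=b^kU(\sqrt{\omega_k}\,x)$ turns $\Delta u+g(u^2)u=\omega u$ into $\Delta U+\tilde f(U)=0$, where
$$\tilde f(s)=-\frac\omega{\omega_k}s+\sum_{i\ge1}\frac{\omega_i}{\omega_k}\,b^{i-k}\,\Gamma_i(b^{k-i}s).$$
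The terms with $i<k$ vanish on $[-2,2]$. Hence $|\tilde f'-f_k'|\le\eta_k$ there whenever $|\omega/\omega_k-1|<\eta_k/2$. Property $(S_k)$ is invariant under this scaling, so Lemma \ref{index} and Propositions \ref{crit} and \ref{nonlin} complete the proof.
\end{proof}

\section{Concluding remarks and examples}\label{final}

The piecewise affine form of $f$ near $0$ and $1$ is only a tool of the construction. Odd polynomials are dense among odd functions in $C^1[-\gamma,\gamma]$. By Theorem \ref{main}, for every $N\ge2$ and $k\ge1$ there is therefore a nonempty open set of real coefficients $(c_1,\dots,c_n)$, for some $n$, such that
$$i\psi_t+\Delta\psi+c_1|\psi|^2\psi+\dots+c_n|\psi|^{2n}\psi=0$$
has a linearly stable radial standing wave with exactly $k$ nodes.

Linear stability depends only on the values of $f$ on the range of $u$, and $f>0$ on $(\frac12,\|u\|_\infty]$. We may thus modify $f$ beyond $\|u\|_\infty$ so that it has a single positive zero and equals $|s|^{p-1}s-s$ for large $|s|$, with any $p>1$. Hence linearly stable sign changing bound states occur in both situations considered in \cite{cghy}: when $f$ has a further zero above the first positive zero of $F$, and when it remains positive with subcritical growth.

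By Lemma \ref{index} and condition (a), our solutions are nondegenerate in all of $H^1(\RR^N)$, that is, $\ker L_+=\operatorname{span}\{\partial_1u,\dots,\partial_Nu\}$. Their Morse index is $(N+1)k+1$, which is the least possible value. Indeed, if a bound state has $k$ zeros, then $u'$ has at least $k$ zeros in $(0,\infty)$. The first lines of the proof of Lemma \ref{plus} give $n(Q_+^1)\ge k$, and then $n(Q_+^0)\ge k+1$ by \eqref{mono}.

Two questions remain open here. The first is whether a sign changing bound state can be linearly stable when $g$ is increasing. The second is the true time of validity of \eqref{long}. In the solutions of Lemma \ref{profile}, the modes of negative energy have frequencies $O(\e^{3/2})$, while the continuous spectrum begins at frequency $1$. By themselves they can resonate with it only through harmonics of very high order, which suggests that the time $c/\delta$ is far from optimal.

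\begin{thebibliography}{99}

\bibitem{bl} H. Berestycki and P.-L. Lions, Nonlinear scalar field equations, I and II, Arch. Rational Mech. Anal. 82 (1983), 313--345 and 347--375.

\bibitem{ba} Th. Busch and J. R. Anglin, Motion of dark solitons in trapped Bose--Einstein condensates, Phys. Rev. Lett. 84 (2000), 2298--2301.

\bibitem{caz} T. Cazenave, Semilinear Schr\"odinger Equations, Courant Lecture Notes 10, Amer. Math. Soc., 2003.

\bibitem{cl} T. Cazenave and P.-L. Lions, Orbital stability of standing waves for some nonlinear Schr\"odinger equations, Comm. Math. Phys. 85 (1982), 549--561.

\bibitem{cgnt} S.-M. Chang, S. Gustafson, K. Nakanishi and T.-P. Tsai, Spectra of linearized operators for NLS solitary waves, SIAM J. Math. Anal. 39 (2007), 1070--1111.

\bibitem{cghy} C. Cort\'azar, M. Garc\'{\i}a-Huidobro and C. S. Yarur, On the existence of sign changing bound state solutions of a quasilinear equation, J. Differential Equations 254 (2013), 2603--2625.

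\bibitem{clc} R. C\^ote and S. Le Coz, High-speed excited multi-solitons in nonlinear Schr\"odinger equations, J. Math. Pures Appl. 96 (2011), 135--166.

\bibitem{cu} S. Cuccagna, On instability of excited states of the nonlinear Schr\"odinger equation, Phys. D 238 (2009), 38--54.

\bibitem{cpv} S. Cuccagna, D. Pelinovsky and V. Vougalter, Spectra of positive and negative energies in the linearized NLS problem, Comm. Pure Appl. Math. 58 (2005), 1--29.

\bibitem{go} V. Georgiev and M. Ohta, Nonlinear instability of linearly unstable standing waves for nonlinear Schr\"odinger equations, J. Math. Soc. Japan 64 (2012), 533--548.

\bibitem{g1} M. Grillakis, Linearized instability for nonlinear Schr\"odinger and Klein--Gordon equations, Comm. Pure Appl. Math. 41 (1988), 747--774.

\bibitem{g2} M. Grillakis, Analysis of the linearization around a critical point of an infinite dimensional Hamiltonian system, Comm. Pure Appl. Math. 43 (1990), 299--333.

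\bibitem{j} C. K. R. T. Jones, An instability mechanism for radially symmetric standing waves of a nonlinear Schr\"odinger equation, J. Differential Equations 71 (1988), 34--62.

\bibitem{jk} C. Jones and T. K\"upper, On the infinitely many solutions of a semilinear elliptic equation, SIAM J. Math. Anal. 17 (1986), 803--835.

\bibitem{kks} T. Kapitula, P. G. Kevrekidis and B. Sandstede, Counting eigenvalues via the Krein signature in infinite-dimensional Hamiltonian systems, Phys. D 195 (2004), 263--282.

\bibitem{mtw} K. McLeod, W. C. Troy and F. B. Weissler, Radial solutions of $\Delta u+f(u)=0$ with prescribed numbers of zeros, J. Differential Equations 83 (1990), 368--378.

\bibitem{pw} R. L. Pego and H. A. Warchall, Spectrally stable encapsulated vortices for nonlinear Schr\"odinger equations, J. Nonlinear Sci. 12 (2002), 347--394.

\bibitem{tang} M. Tang, Uniqueness of bound states to $\Delta u-u+|u|^{p-1}u=0$ in $\RR^n$, $n\ge3$, arXiv:2409.06915.

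\bibitem{ty} T.-P. Tsai and H.-T. Yau, Stable directions for excited states of nonlinear Schr\"odinger equations, Comm. Partial Differential Equations 27 (2002), 2363--2402.

\bibitem{w1} M. I. Weinstein, Modulational stability of ground states of nonlinear Schr\"odinger equations, SIAM J. Math. Anal. 16 (1985), 472--491.

\bibitem{w2} M. I. Weinstein, Lyapunov stability of ground states of nonlinear dispersive evolution equations, Comm. Pure Appl. Math. 39 (1986), 51--67.

\bibitem{zz} C. Zhang and X. Zhang, Uniqueness of bound states for sublinear elliptic equations, arXiv:2606.17840.

\end{thebibliography}

\end{document}
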